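\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\tn}[1]{\mathopen{|\!|\!|}#1\mathclose{|\!|\!|}}
\newcommand{\dd}{\mathrm d}
\newcommand{\deq}{\coloneqq}
\newcommand{\eps}{\varepsilon}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

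\title{The Sharp Order of the Bernstein--Markov\\
and Heat Smoothing Exponents below $L^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $1<p<2$ and $\kappa_p\deq\frac2\pi\arcsin(\frac2p-1)$. Eskenazis and
Ivanisvili proved that the number operator $\cN$, on Gaussian space or on the
Hamming cube of any dimension, satisfies
\[
 \norm{\cN f}_p\lesssim_p n^{1+\kappa_p}\norm f_p\quad(\text{degrees}\leq n)\,,
 \qquad
 \norm{\cN f}_p\gtrsim_p n^{1-\kappa_p}\norm f_p\quad(\text{degrees}\geq n)\,.
\]
The loss $\kappa_p$ comes from the angle of analyticity of the semigroup, and
it was expected to be removable. We show that it is optimal up to a universal
factor: in both inequalities, and in the Gaussian gradient inequality, the true
loss in the exponent is of order $2-p$.

We also prove that the exponent in the second inequality tends to $0$ as
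$p\downarrow1$. On the $d$-dimensional cube, a loss of order $2-p$ persists
for functions all of whose degrees exceed $0.49d$. This is the regime in which
Mendel and Naor wished to apply the inequality.
\end{abstract}

\tableofcontents

\section{Introduction}

We work on two probability spaces. The first is $\R^d$ with the standard
Gaussian measure $\gamma_d$, the gradient $D$, and the Ornstein--Uhlenbeck
operator $\cN\deq-\Delta+x\cdot D$. The second is the cube $\{-1,1\}^d$ with
the uniform measure, where $\cN$ multiplies the monomial
$x^S\deq\prod_{v\in S}x_v$ by $\abs S$. In both cases $\cN$ has eigenvalues
among $0,1,2,\dots$, and $P_t\deq e^{-t\cN}$ is a contraction on every $L^p$.
For a polynomial $f$, let $\spec f$ be the set of eigenvalues that occur in its
Hermite or Walsh expansion.

On either space, put
\[
 M_p(n)\deq\sup_{\spec f\subset[0,n]}\frac{\norm{\cN f}_p}{\norm f_p}\,,
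 \qquad
 R_p(n)\deq\inf_{\spec f\subset[n,\infty)}\frac{\norm{\cN f}_p}{\norm f_p}\,,
\]
and on Gaussian space put
\[
 G_p(n)\deq\sup_{\deg P\leq n}\frac{\norm{DP}_p}{\norm P_p}\,.
\]
These extrema run over non-zero real polynomials in any number of variables.
Orthogonality gives $M_2(n)=R_2(n)=G_2(n)^2=n$. For $1\leq p\leq2$, set
\[
 \kappa_p\deq\frac2\pi\arcsin\Bigl(\frac2p-1\Bigr)\,,
 \qquad\text{so that}\qquad
 \frac{2-p}\pi\leq\kappa_p\leq2-p\,.
\]
In the three theorems below, $c>0$ is a universal constant.

\begin{theorem}[Bernstein--Markov exponent]\label{thm:BM}
For $1\leq p<2$ and $n\geq1$,
\[
 c_p\,n^{(1+c\kappa_p)/2}\leq G_p(n)\leq C_p\,n^{(1+\kappa_p)/2}\,,
\]
and, on both spaces,
\[
 c_p\,n^{1+c\kappa_p}\leq M_p(n)\leq10\,n^{1+\kappa_p}\,.
\]
\end{theorem}

\begin{theorem}[Heat smoothing exponent]\label{thm:HS}
For $1<p<2$ and $n\geq1$, on both spaces,
\begin{equation}\label{eq:HS}
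 c_p\,n^{1-\kappa_p}\leq R_p(n)\leq C_p\,n^{1-c\kappa_p}\,.
\end{equation}
Moreover, if $p$ is sufficiently close to $1$, then
\begin{equation}\label{eq:HS-one}
 R_p(n)\leq C_p\,n^{C\log L/L}\,,\qquad L\deq\log\frac1{p-1}\,,
\end{equation}
with $C$ universal.
\end{theorem}

\begin{theorem}[Degrees proportional to the dimension]\label{thm:linear}
Let $1\leq p<2$ and $0<\eps<1/2$. For every sufficiently large $d$ there is a
non-zero $f:\{-1,1\}^d\to\R$ with $\spec f\subset[(\frac12-\eps)d,d]$ and
\[
 \norm{\cN f}_p\leq C_{p,\eps}\,d^{\,1-c\kappa_p}\,\norm f_p\,.
\]
\end{theorem}

The bounds with exponent $\kappa_p$ are due to Eskenazis and Ivanisvili
\cite{EIgauss,EIcube} and are recalled in Section~\ref{sec:tight}. All the
other bounds are proved here.

\begin{remark}[Scope]
The theorems identify the loss in the exponent up to a constant factor. They do
not identify it exactly. For $p$ close enough to $2$, our proofs of
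Theorem~\ref{thm:BM} and of \eqref{eq:HS} allow $c=1/13$. We make no claim
about the cube for $p>2$.
\end{remark}

\subsection{The Bernstein--Markov exponent}

On the line, Freud \cite{Freud} showed that differentiating a polynomial of
degree $n$ costs a factor of order $\sqrt n$ in $L^p(\gamma_1)$. Eskenazis and
Ivanisvili asked whether the constant can be made independent of the dimension,
that is, whether $G_p(n)\leq C_p\sqrt n$ \cite[Question~3]{EIgauss}. They also
conjectured the discrete analogue $M_p(n)\leq C_pn$ \cite{EIcube}. Kosov
\cite{Kosov} answered the Gaussian question for even integers $p$. Chen,
Chewi, Lu, and Zhang \cite{CCLZ} then obtained the sharp order $\sqrt{n/p}$ for
all $p\geq2$. They observed that products of coordinates rule out $p=1$, and
proposed $G_p(n)\leq C\sqrt{n/(p-1)}$ for $1<p<2$.

Theorem~\ref{thm:BM} shows that the situation below $2$ is the opposite of the
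one above it. For $p\geq2$ the whole loss in the Gaussian bound of
\cite{EIgauss} can be removed. For $p<2$ a fixed proportion of it cannot, however
close $p$ is to $2$.

The main ingredient is Theorem~\ref{thm:move}. It produces a function $g$ with
spectrum near $n$ and two approximations of $g$ in $L^{2-\delta}$. One has all
its degrees below $n^{1-c\delta}$, and the other has all its degrees above
$n^{1+c\delta}$. Both approximations are orthogonal to $g$, yet the semigroup
acts on them, in the $L^{2-\delta}$ norm, almost as it acts on $g$.

The source of this effect is a sum of $K$ independent copies of a complex
exponential. The $L^p$ norm of such a sum obeys two estimates, one from the
variance and one from the $L^p$ norms of the summands. We choose $K$ so that
the two estimates cross at the function under consideration. Along the orbit of
$e^{it\cN}$, the logarithm of the better estimate then has a corner at $t=0$,
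of size proportional to $\delta$. The Poisson integral of a corner carries a
logarithm, and this lets us move the spectrum by the relative amount
$\delta\log(1/\delta)$ using degree $\delta^{-6}$. Composing the construction
with itself multiplies the gains and the degrees. The two logarithms cancel in
the exponent, which leaves the order $\delta$.

\subsection{The heat smoothing exponent and its consequences}

In their work on super-expanders, Mendel and Naor \cite{MN} proved an estimate
of the form
\begin{equation}\label{eq:MN}
 \norm{P_tf}_p\leq C'e^{-c'n\min\{t,t^a\}}\norm f_p\,,
 \qquad\spec f\subset[n,\infty)\,,\quad t\geq0\,,
\end{equation}
on the cube, for functions with values in any $K$-convex space. Here $c',C'>0$
and $a\geq1$ do not depend on $n$ or $d$. Their heat smoothing conjecture is the
assertion that $a=1$ is possible. Heilman, Mossel, and Oleszkiewicz \cite{HMO}
treated scalar functions with $n=1$, and Eskenazis and Ivanisvili \cite{EItail}
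treated analytic polynomials in Gaussian space. Let $a_p$ be the infimum of
the admissible values of $a$ for real-valued functions.

\begin{corollary}[The Mendel--Naor exponent]\label{cor:MN}
For $1<p<2$,
\[
 \frac1{1-c\kappa_p}\leq a_p\leq\frac1{1-\kappa_p}\,,
\]
and $a_p\to\infty$ as $p\downarrow1$.
\end{corollary}

The application in \cite[Remark~7.5]{MN} would require only the inequality
$\norm{\cN f}_p\geq c_pd\,\norm f_p$ for $\spec f\subset[d/10,d]$. Ivanisvili,
Vershynin, and Xie \cite{IVX} showed that at $p=1$ this inequality fails for
degrees proportional to $d$. Theorem~\ref{thm:linear} shows that it fails by a
power of $d$ for every $p<2$.

By duality, Theorem~\ref{thm:HS} limits the rate in Jackson's theorem. The rate
$n^{-1/2}$, which holds on the line, has no dimension-free version above $L^2$.

\begin{corollary}[Polynomial approximation]\label{cor:Jackson}
Let $2<q<\infty$ and $p\deq q/(q-1)$. For every $n\geq1$ there are $d$ and a
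non-constant $g\in W^{1,q}(\gamma_d)$ such that
\[
 \inf_{\deg P<n}\norm{g-P}_q\geq c_q\,n^{-(1-c\kappa_p)/2}\,\norm{Dg}_q\,.
\]
\end{corollary}

Appendix~\ref{app:related} credits the ideas that enter the proofs.

\section{Preliminaries}\label{sec:prelim}

Unless they carry subscripts, $c$ and $C$ denote positive universal constants.
All our examples are multilinear polynomials $P=\sum_S\widehat P(S)x^S$. On both
spaces $\cN x^S=\abs S\,x^S$, so $\spec P$ is the set of degrees of the
monomials of $P$. One construction therefore serves for both spaces.

\subsection{Admissible inputs}

We use two standard inequalities for independent centered complex random
variables $Z_i$. Symmetrization gives
\begin{equation}\label{eq:type}
 \Bigl\lVert\sum_iZ_i\Bigr\rVert_p
 \leq2\,\Bigl(\sum_i\norm{Z_i}_p^p\Bigr)^{1/p}\,,\qquad1\leq p\leq2\,.
\end{equation}
Rosenthal's inequality \cite{Rosenthal} provides a universal $A\geq2$ with
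\begin{equation}\label{eq:Rosenthal}
 \E\Bigl\lvert\sum_iZ_i\Bigr\rvert^s
 \leq\frac A2\,\Bigl\{\Bigl(\sum_i\E\abs{Z_i}^2\Bigr)^{s/2}
       +\sum_i\E\abs{Z_i}^s\Bigr\}\,,\qquad2\leq s\leq3\,.
\end{equation}
This constant $A$ is fixed for the rest of the paper.

Given $0<\nu\leq1$, call a real random variable $X$ \emph{admissible} if
\[
 \E X=0\,,\qquad\E X^2=1\,,\qquad\E\abs X^{2+\nu}\leq A\,.
\]
Uniform signs and standard Gaussians are admissible. By H\"older's inequality,
\begin{equation}\label{eq:flat}
 \E X^2=1\ \text{ and }\ \E\abs X^{2+\nu}\leq A'
 \quad\Longrightarrow\quad\E\abs X\geq(A')^{-1/\nu}\,.
\end{equation}

For a multilinear $P$ with complex coefficients and $1\leq s\leq2+\nu$, define
the norm
\[
 \tn P_s\deq\sup\,\norm{P(X_1,X_2,\dots)}_s\,,
\]
where the supremum is over independent admissible $X_v$. The $L^2$ norm does
not depend on the inputs, and we write it $\norm P_2$. Taking signs as inputs
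shows that
\begin{equation}\label{eq:coef}
 \abs{\widehat P(S)}\leq\tn P_s\qquad\text{for every }S\,.
\end{equation}
We say that a real multilinear polynomial $h$ \emph{preserves admissibility} if
its value at independent admissible inputs is always admissible.

\subsection{Frequencies of nearby functions}

The next lemma turns approximation in $L^p$ into the inequalities we want.

\begin{lemma}[Transfer of frequency]\label{lem:transfer}
Let $1\leq p\leq2$, $\lambda>0$, and $0<b\leq1$. Let $f$ and $g$ be polynomials,
on either space, with
\[
 \norm g_2=1\,,\qquad\norm g_1\geq b\,,\qquad\norm{f-g}_p\leq b/8\,.
\]
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\spec g\subset[\lambda,\infty)$, then
$\norm{\cN f}_p\geq c_b\lambda\,\norm f_p$. On Gaussian space, also
$\norm{Df}_p\geq c_b\sqrt\lambda\,\norm f_p$.
\item If $\spec g\subset[0,\lambda]$ and $t\deq b/(8\lambda)$, then
$\norm{P_tf}_p\geq\frac12\norm f_p$. The polynomial $F\deq(1+t\cN)^{-1}f$ is
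non-zero, has the same spectrum as $f$, and satisfies
$\norm{\cN F}_p\leq6b^{-1}\lambda\,\norm F_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both parts $\norm f_p\geq7b/8$.

(i) Take $t\deq\lambda^{-1}\log(8/b)$. Then
$\norm{P_tf}_p\leq\norm{P_tg}_2+b/8\leq b/4$, and hence
$\norm{f-P_tf}_p\geq\frac57\norm f_p$. The left side is at most
$t\,\norm{\cN f}_p$. On Gaussian space it is also at most
$\sqrt{2t}\,\norm{Df}_p$. To see this, let $X,Y$ be independent standard
Gaussian vectors and differentiate $f(X\cos\theta+Y\sin\theta)$ in $\theta$. The
derivative has $L^p$ norm at most $\norm{Df}_p$, and Mehler's formula requires
only the range $0\leq\theta\leq\arccos e^{-t}\leq\sqrt{2t}$.

(ii) Let $T$ be $P_t$ or $(1+t\cN)^{-1}$. Each is a contraction on $L^p$, and
$\norm{g-Tg}_2\leq t\lambda=b/8$. Thus
$\norm{f-Tf}_p\leq3b/8\leq\frac37\norm f_p$ and
$\norm{Tf}_p\geq\frac47\norm f_p$. Since $t\cN F=f-F$, we obtain
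$t\,\norm{\cN F}_p\leq\frac34\norm F_p$.
\end{proof}

\section{Moving the spectrum in \texorpdfstring{$L^p$}{Lp}}\label{sec:move}

This section proves the following approximation theorem.

\begin{theorem}[Displacement of the spectrum]\label{thm:move}
There is $\delta_0>0$ with the following property. Let $0<\delta\leq\delta_0$ and
\[
 \nu\deq\delta^2\,,\qquad k\deq\delta^{-6}\,,\qquad
 \beta\deq\frac\delta{2\pi}\log\frac1\delta\,.
\]
For every integer $m\geq0$ there are real multilinear polynomials $g,f_-,f_+$ in
at most $C_\delta^m$ variables such that $g$ preserves admissibility,
\begin{equation}\label{eq:move-error}
 \tn{g-f_\pm}_{2-\delta}\leq e^{-\delta^{-3}/4}\,,
\end{equation}
and
\[
 \spec f_-\subset[0,n_-]\,,\qquad
 \spec g\subset[\lambda_-,\lambda_+]\,,\qquad
 \spec f_+\subset[n_+,(3k)^m]\,,
\]
where
\[
 \lambda_\pm\deq\bigl(k(1\pm4\delta)\bigr)^m\,,\qquad
 n_\pm\deq\bigl(k(1\pm(\beta-9\delta))\bigr)^m\,.
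\]
In particular,
\begin{equation}\label{eq:gap}
 \lambda_-\geq n_-^{1+\delta/40}\,,\qquad\lambda_+\leq n_+^{1-\delta/40}\,.
\end{equation}
\end{theorem}

The argument has four steps.
\begin{enumerate}
\item \emph{Exponential sums.} Section~\ref{sec:exp} introduces an analytic
family $\Psi(z)$ whose Taylor coefficients are homogeneous polynomials, and
bounds its norm uniformly over admissible inputs.
\item \emph{A contour integral.} Section~\ref{sec:contour} converts a corner in
such a bound into approximation by a shorter range of Taylor coefficients.
\item \emph{One step.} Section~\ref{sec:step} applies this to $\Psi(1)$. The
result is a polynomial $h$ that preserves admissibility and whose spectrum can
be moved by a relative amount of about $\beta$ in either direction.
\item \emph{Composition.} Section~\ref{sec:amplify} substitutes $h$ into itself
$m$ times, with an error that stays bounded in $m$.
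\end{enumerate}

\subsection{Exponential sums}\label{sec:exp}

In this subsection $k$ is a large real number, $0<\nu\leq1$, and $W\geq2\sqrt k$.
Put
\begin{equation}\label{eq:N}
 N\deq\bigl\lceil(C_1W^3)^{2/\nu}\bigr\rceil\,,\qquad
 E(w)\deq\prod_{l=1}^N\Bigl(1+\frac{wx_l}{\sqrt N}\Bigr)\,,\qquad w\in\mathbb C\,,
\end{equation}
where the universal constant $C_1\geq1$ is chosen in the next proof. Take $K$
disjoint blocks of $N$ variables, and let $E^{(i)}$ be the copy of $E$ on the
$i$-th block. For $\zeta\in\mathbb C$ with $\abs\zeta^2=k$, define
\[
 \Psi(z)\deq\frac{e^{-k/2}}{\sqrt K}\sum_{i=1}^K\bigl(E^{(i)}(z\zeta)-1\bigr)
 =\sum_{j\geq1}z^j\Psi_j\,,
 \qquad
 \Psi^\circ(z)\deq\sum_{k/2\leq j\leq2k}z^j\Psi_j\,.
\]
The polynomial $\Psi_j$ is homogeneous of degree $j$, and each of its monomials
lies in a single block.

\begin{lemma}[Norms of the exponential sums]\label{lem:Psi}
If $k$ exceeds a universal constant, the following hold.
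\begin{enumerate}[label=\textup{(\roman*)}]
\item For $\abs w\leq W$ and $1\leq s\leq2+\nu$,
\[
 \tn{E(w)}_s\leq\exp\Bigl\{1+\frac{\abs w^2}2+\frac{s-2}2\,(\re w)^2\Bigr\}\,.
\]
\item $\norm{\Psi(z)}_2\leq e^{k(\abs z^2-1)/2}$ for all $z$, and
$\norm{\Psi(1)}_2^2\geq0.9$.
\item For $\abs{z\zeta}\leq W$ and $1\leq p\leq2$,
\[
 \tn{\Psi(z)}_p\leq11\,K^{1/p-1/2}
 \exp\Bigl\{\frac k2\,(\abs z^2-1)-\frac{2-p}2\,(\re z\zeta)^2\Bigr\}\,.
\]
\item $\norm{\Psi(z)-\Psi^\circ(z)}_2\leq e^{-k/20}$ for $\abs z\leq1.01$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For every $u\in\mathbb C$,
\[
 \abs{1+u}^s\leq1+s\re u+\frac s2\,\bigl\{(s-1)(\re u)^2+(\im u)^2\bigr\}
 +C\,\abs u^{2+\nu}\,.
\]
This is Taylor's formula when $\abs u\leq1/2$. When $\abs u>1/2$, each term is
$O(\abs u^{2+\nu})$. Insert $u=wX_l/\sqrt N$, take expectations, and multiply
over $l$. This gives
\[
 \log\E\abs{E(w)}^s\leq\frac s2\,\bigl\{\abs w^2+(s-2)(\re w)^2\bigr\}
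 +CAW^3N^{-\nu/2}\,.
\]
The last term is at most $1$ if $C_1\geq CA$.

(ii) The $\Psi_j$ are orthogonal, and
\begin{equation}\label{eq:Poisson}
 \norm{\Psi_j}_2^2=e^{-k}\binom Nj\Bigl(\frac kN\Bigr)^j\leq e^{-k}\,\frac{k^j}{j!}\,.
\end{equation}
Summing gives the first claim. Since $N\geq64k^3$, we also have
$\norm{\Psi(1)}_2^2\geq e^{-k^2/(2N)}-e^{-k}\geq0.9$.

(iii) Combine \eqref{eq:type}, the inequality $\tn{E(w)-1}_p\leq2\,\tn{E(w)}_p$,
and part (i).

(iv) Use \eqref{eq:Poisson} and Chernoff's bound. The indices $j<k/2$ contribute
at most $1.01^ke^{-0.15k}$ to the squared norm. The indices $j>2k$ contribute at
most $2^{-2k}e^{k(2\cdot1.01^2-1)}\leq e^{-0.3k}$.
\end{proof}

\subsection{A contour integral}\label{sec:contour}

Write $u(t)\deq\max\{\sin2t,0\}$. The logarithm in the next estimate is caused
by the corner of $u$ at $t=0$.

\begin{lemma}[Gain from a corner]\label{lem:contour}
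Let $V(z)=\sum_jz^jV_j$ be a polynomial with coefficients in a complex normed
space, and let $\tau\geq0$. Suppose that $\norm{V(e^{it})}\leq e^{-\tau u(t)}$ for
all real $t$, or that $\norm{V(e^{it})}\leq e^{-\tau u(-t)}$ for all real $t$.
Then, for $0<\delta\leq1$ and every integer $n\geq0$,
\[
 \operatorname{dist}\bigl(V(e^{-\delta}),\operatorname{span}\{V_j:j<n\}\bigr)
 \leq\frac2\delta\,\exp\Bigl\{-\delta n-\frac{2\tau\delta}\pi\log\frac1\delta\Bigr\}\,.
\]
\end{lemma}

\begin{proof}
The function
\[
 F(z)\deq\frac1\pi\mp\frac i2\,z^2-\frac2\pi\sum_{j\geq1}\frac{z^{4j}}{4j^2-1}
\]
is holomorphic in the unit disc and continuous on its closure. The Fourier
series of $\abs{\sin2t}$ shows that $\re F(e^{it})=u(\pm t)$. Choose the sign
that matches the hypothesis. At $r\deq e^{-\delta}$, summing the series gives
\[
 \re F(r)=\frac{r^{-2}-r^2}\pi\operatorname{artanh}(r^2)
 =\frac{\sinh2\delta}\pi\,\log\coth\delta
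 \geq\frac{2\delta}\pi\log\frac1\delta\,.
\]
Now set
\[
 e_*\deq\frac1{2\pi i}\oint_{\abs z=1}V(z)\,\frac{r^n}{z^n}\,
 e^{\tau(F(z)-F(r))}\,\frac{\dd z}{z-r}\,.
\]
For $j\geq n$, Cauchy's formula shows that $V_j$ enters $e_*$ with coefficient
$r^j$. Hence $V(r)-e_*$ lies in the span of the $V_j$ with $j<n$. On the circle
$\norm{V(z)e^{\tau F(z)}}\leq1$, so
$\norm{e_*}\leq(1-r)^{-1}r^ne^{-\tau\re F(r)}$. Finally, $1-r\geq\delta/2$.
\end{proof}

\subsection{One step}\label{sec:step}

Let $\delta$ be small, let $\nu,k,\beta$ be as in Theorem~\ref{thm:move}, and
choose
\[
 p\deq2-\delta\,,\qquad W\deq2\sqrt k\,,\qquad
 K\deq\lceil e^{(1+\delta)k}\rceil\,,\qquad\zeta\deq\sqrt k\,e^{-i\pi/4}\,.
\]
Since $\delta^2k=\delta^{-4}$, any fixed power of $1/\delta$ is negligible in
comparison with $e^{c\delta^2k}$. We use this repeatedly.

\begin{proposition}[A single displacement]\label{prop:step}
For all sufficiently small $\delta$ there are real polynomials $h,h_-,h_+$, each
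a linear combination of single-block monomials, such that $h$ preserves
admissibility, $\tn{h-h_\pm}_p\leq e^{-\delta^2k}$, and
\begin{gather*}
 \spec h\subset[k(1-4\delta),\,k(1+4\delta)]\,,\\
 \spec h_-\subset[k/2,\,k(1-\beta+7\delta)]\,,\qquad
 \spec h_+\subset[k(1+\beta-7\delta),\,2k]\,.
\end{gather*}
\end{proposition}

\begin{proof}
\emph{Construction of $h$.}
Put $s\deq2+\nu$ and expand $E(z\zeta)=\sum_jz^jE_j$. Apply Cauchy's estimate
and Lemma~\ref{lem:Psi}(i) on the circles $\abs z=e^{\pm\delta}$. Since
$\frac12(e^{\pm2\delta}-1)\leq\pm\delta+1.1\delta^2$ and
$\frac12\nu e^{2\delta}\leq0.6\delta^2$, we obtain
\[
 e^{-k/2}\,\tn{E_j}_s\leq\exp\bigl\{-\delta\abs{j-k}+1.8\delta^2k\bigr\}\,.
\]
Let $I$ be the set of integers $j$ with $\abs{j-k}\leq4\delta k$. Summing over
$j\notin I$ gives
\begin{equation}\label{eq:window}
 e^{-k/2}\sum_{j\notin I}\tn{E_j}_s\leq e^{-2\delta^2k}\,,
 \qquad\text{hence}\qquad
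 \Bigl\lVert\Psi(1)-\sum_{j\in I}\Psi_j\Bigr\rVert_2\leq e^{-2\delta^2k}\,.
\end{equation}
By Lemma~\ref{lem:Psi}(ii), $\norm{\sum_{j\in I}\Psi_j}_2^2\geq1/2$. So there is
$\omega\in\{1,i\}$ for which
$\sigma\deq\norm{\re(\omega\sum_{j\in I}\Psi_j)}_2\geq1/2$. Define
\[
 h\deq\frac1\sigma\re\Bigl(\omega\sum_{j\in I}\Psi_j\Bigr)
 =\frac1{\sqrt K}\sum_{i=1}^K\phi^{(i)}\,,
 \qquad
 \phi\deq\frac{e^{-k/2}}\sigma\re\Bigl(\omega\sum_{j\in I}E_j\Bigr)\,.
\]

\emph{Admissibility.}
The polynomial $\phi$ has no constant term, and $\norm\phi_2=1$. Because
$(\re\zeta)^2=k/2$, Lemma~\ref{lem:Psi}(i) and \eqref{eq:window} give
$\tn\phi_s\leq8e^{\nu k/4}$. Therefore
\[
 K^{-\nu/2}\,\tn\phi_s^s
 \leq512\exp\Bigl\{-\frac{\nu k}2\Bigl(\delta-\frac\nu2\Bigr)\Bigr\}\leq1\,,
\]
since $\nu\delta k=\delta^{-3}$. By \eqref{eq:Rosenthal}, $\tn h_s^s\leq A$, so
$h$ preserves admissibility.

\emph{The corner.}
Let $z=e^{\pm\delta+it}$. Then
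\[
 K^{1/p-1/2}\leq2\exp\Bigl\{\frac{\delta k}4\,(1+3\delta)\Bigr\}\,,
 \qquad
 (\re z\zeta)^2=\frac k2\,e^{\pm2\delta}(1+\sin2t)
 \geq\frac k2\,(1+\sin2t-4\delta)\,.
\]
Use Lemma~\ref{lem:Psi}(iii) where $\sin2t>0$, and Lemma~\ref{lem:Psi}(ii)
elsewhere. In both cases
\[
 \tn{\Psi(z)}_p\leq22\exp\Bigl\{\pm\delta k+3\delta^2k-\frac{\delta k}4\,u(t)\Bigr\}\,.
\]
The right side is at least $e^{-2\delta k}$, so it dominates the error in
Lemma~\ref{lem:Psi}(iv). Thus
\begin{equation}\label{eq:corner}
 \tn{\Psi^\circ(e^{\pm\delta+it})}_p
 \leq\exp\Bigl\{\pm\delta k+4\delta^2k-\frac{\delta k}4\,u(t)\Bigr\}\,.
\end{equation}
We now apply Lemma~\ref{lem:contour} twice, with the norm $\tn\cdot_p$ and
$\tau\deq\delta k/4$. For this value,
$\frac{2\tau\delta}\pi\log\frac1\delta=\beta\delta k$.

\emph{Lowering the spectrum.}
Take $V(z)\deq e^{-\delta k-4\delta^2k}\,\Psi^\circ(e^\delta z)$ and
$n\deq\lceil k(1-\beta+7\delta)\rceil$. By \eqref{eq:corner}, the lemma applies.
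It gives a linear combination $\Psi_-$ of the $\Psi_j$ with $k/2\leq j<n$ such
that
\[
 \tn{\Psi^\circ(1)-\Psi_-}_p
 \leq\frac2\delta\exp\bigl\{\delta k+4\delta^2k-\delta n-\beta\delta k\bigr\}
 \leq\frac2\delta\,e^{-3\delta^2k}\,.
\]

\emph{Raising the spectrum.}
Let $J\deq\lfloor2k\rfloor$ and $\ell\deq\lfloor k(1+\beta-7\delta)\rfloor$. Take
$V(z)\deq e^{\delta k-4\delta^2k}\,z^J\Psi^\circ(e^{-\delta}/z)$ and
$n\deq J-\ell$. This $V$ is a polynomial, its $j$-th coefficient is a multiple
of $\Psi_{J-j}$, and \eqref{eq:corner} gives the hypothesis with $u(-t)$. We
obtain a linear combination $\Psi_+$ of the $\Psi_j$ with $\ell<j\leq2k$ such
that
\[
 \tn{\Psi^\circ(1)-\Psi_+}_p
 \leq\frac2\delta\exp\bigl\{-\delta k+4\delta^2k+\delta\ell-\beta\delta k\bigr\}
 \leq\frac2\delta\,e^{-3\delta^2k}\,.
\]

Set $h_\pm\deq\sigma^{-1}\re(\omega\Psi_\pm)$. The last two estimates,
\eqref{eq:window}, and Lemma~\ref{lem:Psi}(iv) yield
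\[
 \tn{h-h_\pm}_p
 \leq2\,\Bigl(e^{-2\delta^2k}+e^{-k/20}+\frac2\delta\,e^{-3\delta^2k}\Bigr)
 \leq e^{-\delta^2k}\,.\qedhere
\]
\end{proof}

\subsection{Composition}\label{sec:amplify}

For multilinear $P$ and $h$, let $P\circ h$ be obtained by replacing each
variable $x_v$ of $P$ with a copy $h^{(v)}$ of $h$ in its own new variables.
Replacing every $h^{(v)}$ by an approximation would cause an error that grows
with $P$. We instead keep all terms in which only a small proportion of the
factors are errors. What remains is exponentially small in the degree.

\begin{proposition}[Amplification]\label{prop:amplify}
Let $1\leq p\leq2$, $k\geq4$, $K\leq2e^{4k}$, and $0<\eta<1$. Let $h,\widetilde h$
be real linear combinations of single-block monomials of degree at least $k/2$,
on $K$ blocks of $N$ variables. Suppose that $h$ preserves admissibility and that
\[
 \tn{h-\widetilde h}_p\leq\eps\,,\qquad
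 \theta\deq4e^{20}N^2\eps^\eta\leq\frac12\,,\qquad
 \spec\widetilde h\subset[a,b]\,,\qquad\deg(h-\widetilde h)\leq b'\,.
\]
Define $g_0\deq x_1$ and $g_{m+1}\deq g_m\circ h$. Then $g_m$ preserves
admissibility, and there is a real multilinear $f_m$ in the same $(KN)^m$
variables with
\[
 \tn{g_m-f_m}_p\leq2\theta\,,\qquad
 \spec f_m\subset\bigl[((1-\eta)a)^m,\,(b+\eta b')^m\bigr]\,.
\]
\end{proposition}

\begin{proof}
The claim about $g_m$ follows by induction. Put $r\deq h-\widetilde h$ and
$\rho\deq e^{-20}N^{-2}$. Introduce the weighted coefficient norm
\[
 [P]\deq\sum_S\abs{\widehat P(S)}\,\rho^{\abs S}\,,
\]
which is multiplicative for polynomials in disjoint sets of variables. We have
$\tn r_p\leq1$ and $\tn{\widetilde h}_p\leq2$, and there are at most $KN^j$
single-block monomials of degree $j$. By \eqref{eq:coef},
\begin{equation}\label{eq:weights}
 [\widetilde h]+[r]\leq3K\sum_{j\geq k/2}(N\rho)^j
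 \leq12\,e^{-6k}N^{-k/2}\leq\rho\,.
\end{equation}

Let $f_0\deq x_1$ and
\[
 f_{m+1}\deq\sum_S\widehat{f_m}(S)
 \sum_{\substack{T\subset S\\\abs T\leq\eta\abs S}}\
 \prod_{v\in T}r^{(v)}\prod_{v\in S\setminus T}\widetilde h^{(v)}\,.
\]
A term indexed by $S$ has degrees between $(1-\eta)a\abs S$ and
$(b+\eta b')\abs S$. This proves the claim about $\spec f_m$. These degrees are
also at least $2\abs S$, so every monomial of $f_m$ has degree at least $2^m$. By
\eqref{eq:weights}, $[f_{m+1}]\leq[f_m]$, and hence $[f_m]\leq1$ for all $m$.

The difference $f_m\circ h-f_{m+1}$ is the same sum taken over
$\abs T>\eta\abs S$. For each $S$ there are at most $2^{\abs S}$ such sets $T$.
By independence, each product has norm at most $2^{\abs S}\eps^{\eta\abs S}$.
Since $4\eps^\eta=\rho\theta$,
\[
 \tn{f_m\circ h-f_{m+1}}_p
 \leq\sum_S\abs{\widehat{f_m}(S)}\,(\rho\theta)^{\abs S}\leq\theta^{2^m}\,.
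\]
At independent admissible inputs, the variables $h^{(v)}$ are again independent
and admissible. Therefore $\tn{(g_m-f_m)\circ h}_p\leq\tn{g_m-f_m}_p$, and
\[
 \tn{g_{m+1}-f_{m+1}}_p\leq\tn{g_m-f_m}_p+\theta^{2^m}\,.
\]
Summing over $m$ bounds the error by $2\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:move}]
Apply Proposition~\ref{prop:amplify} to the polynomials of
Proposition~\ref{prop:step}, with $\widetilde h=h_\pm$, $\eta=\delta$,
$\eps=e^{-\delta^{-4}}$, and $b'=2k$. By \eqref{eq:N},
$\log N\leq C\delta^{-2}\log(1/\delta)$, whereas $\eps^\eta=e^{-\delta^{-3}}$.
Hence $2\theta\leq e^{-\delta^{-3}/4}$ for small $\delta$, which is
\eqref{eq:move-error}.

The polynomial $g\deq g_m$ is the same for both signs, and its spectrum lies in
$[\lambda_-,\lambda_+]$. The spectra of $f_\pm$ are as stated because
\begin{gather*}
 k(1-\beta+7\delta)+2\delta k=k(1-\beta+9\delta)\,,\\
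 (1-\delta)\,k(1+\beta-7\delta)\geq k(1+\beta-9\delta)\,,\qquad
 2k+2\delta k\leq3k\,.
\end{gather*}
Finally, $\beta\to0$ and $\delta/\beta\to0$ as $\delta\downarrow0$. For $m\geq1$,
each of $\log\lambda_-/\log n_--1$ and $1-\log\lambda_+/\log n_+$ is independent
of $m$ and equals
\[
 (1+o(1))\,\frac\beta{\log k}=(1+o(1))\,\frac\delta{12\pi}\,.
\]
Since $12\pi<40$, this gives \eqref{eq:gap}.
\end{proof}

\section{Proof of the main theorems and their consequences}\label{sec:main}

Decrease $\delta_0$, if necessary, so that
\begin{equation}\label{eq:small}
 72\,e^{-\delta^{-3}/4}\leq(9A)^{-\delta^{-2}}\,,\qquad0<\delta\leq\delta_0\,.
\end{equation}
Given $1\leq p<2$, we shall use Theorem~\ref{thm:move} with
\[
 \delta\deq\min\{2-p,\delta_0\}\geq\delta_0\kappa_p\,.
\]
As $p\leq2-\delta$, its error bound holds in $L^p$. The constant $c$ in the main
theorems may be taken to be $\delta_0/240$.

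\subsection{The order of the exponents}

\begin{proof}[Proof of the lower bounds in Theorem~\ref{thm:BM} and the upper bound in \eqref{eq:HS}]
Evaluate $g$ and $f_\pm$ at Gaussians or at signs, according to the space. By
\eqref{eq:flat}, $\norm g_1\geq b\deq A^{-\delta^{-2}}$. By
\eqref{eq:move-error} and \eqref{eq:small}, $\norm{g-f_\pm}_p\leq b/8$. So
Lemma~\ref{lem:transfer} applies, with constants independent of $m$.

Given $n$, take the largest $m$ with $n_-\leq n$. Then $n_-\geq n/k$.
Lemma~\ref{lem:transfer}(i) for $f_-$ and \eqref{eq:gap} give
\[
 M_p(n)\geq c_p\lambda_-\geq c_p'\,n^{1+\delta/40}\,,\qquad
 G_p(n)\geq c_p\sqrt{\lambda_-}\geq c_p'\,n^{(1+\delta/40)/2}\,.
\]
Next take the smallest $m$ with $n_+\geq n$. Then $n_+\leq2kn$, and
Lemma~\ref{lem:transfer}(ii) for $f_+$ gives
\[
 R_p(n)\leq C_p\lambda_+\leq C_p'\,n^{1-\delta/40}\,.
\]
As $p\uparrow2$, we have $\delta=2-p$ and $(\delta/40)/\kappa_p\to\pi/40>1/13$.
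\end{proof}

\subsection{The limit \texorpdfstring{$p\downarrow1$}{p to 1}}

Near $p=1$, real exponentials stay bounded in $L^p$ on a very long interval of
parameters. This moves the spectrum from $k$ to $e^{ck}$ in one step.

\begin{proof}[Proof of \eqref{eq:HS-one}]
Define $k$ by $p-1=k^{-1}e^{-k/500}$. For $p$ close to $1$, the number $k$ is
large and comparable to $L$. In Section~\ref{sec:exp}, choose
\[
 \nu\deq1\,,\qquad Z\deq e^{k/1000}\,,\qquad W\deq Z\sqrt k\,,\qquad
 K\deq\lceil e^{4k}\rceil\,,\qquad\zeta\deq\sqrt k\,.
\]
Then $(p-1)W^2=1$ and $N\leq Ck^3e^{0.006k}$.

\emph{The polynomial $h$.}
Put $\sigma\deq\norm{\Psi^\circ(1)}_2$, which is at least $1/2$ by
Lemma~\ref{lem:Psi}(ii) and (iv). Let
$h\deq\sigma^{-1}\Psi^\circ(1)=K^{-1/2}\sum_i\phi^{(i)}$. Cauchy's estimate on
$\abs z=1$ and Lemma~\ref{lem:Psi}(i) give $\tn\phi_3\leq Cke^{k/2}$. Thus
$K^{-1/2}\tn\phi_3^3\leq1$, and $h$ preserves admissibility by
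\eqref{eq:Rosenthal}.

\emph{Approximation by high degrees.}
Parts (ii) and (iii) of Lemma~\ref{lem:Psi} give
\[
 \tn{\Psi(z)}_p\leq e^{-3k/8}\quad(\abs z\leq1/2)\,,\qquad
 \tn{\Psi(z)}_p\leq e^{2k}\quad(z\in[-Z,Z])\,.
\]
Put $R\deq2^{19}$ and $\ell\deq\lfloor kZ/R\rfloor$. Let $\Lambda$ be a complex
linear functional of norm at most one, with respect to $\tn\cdot_p$, that
vanishes on all $\Psi_j$ with $j>\ell$. Then $Q(z)\deq\Lambda(\Psi(z))$ is a
polynomial of degree at most $\ell$, and it obeys the two bounds above.

By Bernstein's growth lemma \cite{BE}, a polynomial of degree $\ell$ bounded by
$1$ on $[-1,1]$ is bounded by
$(\abs w+\sqrt{1+\abs w^2})^\ell\leq e^{\ell\abs w}$ at every $w\in\mathbb C$.
Hence $\abs Q\leq e^{3k}$ on $\abs z=R$. The three-circles theorem, with radii
$1/2$, $1$, and $R$, now gives
\[
 \log\abs{Q(1)}\leq-\frac{19}{20}\cdot\frac{3k}8+\frac{3k}{20}\leq-\frac k5\,.
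\]
By the Hahn--Banach theorem, $\Psi(1)$ is within $e^{-k/5}$ of the span of the
$\Psi_j$ with $j>\ell$. Take real parts and use Lemma~\ref{lem:Psi}(iv). We
obtain a real $\widetilde h$, made of single-block monomials, with
\[
 \spec\widetilde h\subset[2Z,N]\,,\qquad
 \tn{h-\widetilde h}_p\leq2\,(e^{-k/5}+e^{-k/20})\leq e^{-k/25}\,.
\]

\emph{Composition.}
Apply Proposition~\ref{prop:amplify} with $\eta=1/2$. Here
$\theta\leq Ck^6e^{0.012k-0.02k}$, so $2\theta\leq1/(8A)$ for large $k$. We
obtain
\[
 \spec g_m\subset[0,(2k)^m]\,,\qquad\spec f_m\subset[Z^m,\infty)\,,\qquad
 \norm{g_m-f_m}_p\leq\frac1{8A}\,.
\]
By \eqref{eq:flat}, $\norm{g_m}_1\geq1/A$. Lemma~\ref{lem:transfer}(ii), with the
least $m$ for which $Z^m\geq n$, yields
\[
 R_p(n)\leq6A\,(2k)^m\leq12Ak\;n^{1000\log(2k)/k}\,.
\]
Since $k\asymp L$, this is \eqref{eq:HS-one}.
\end{proof}

\subsection{Degrees proportional to the dimension}

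We replace each variable by a random parity of $d$ new variables. Monomials of
$f_+$ then acquire degree close to $d/2$, while those of $g$ do not.

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Take the largest $m$ for which $H\deq(3k)^m$ satisfies $H^3\leq d$. Let $g$ and
$f_+$ be given by Theorem~\ref{thm:move}. They have degree at most $H$ and depend
on $M\leq H^{C_\delta}$ variables. All asymptotic notation refers to
$d\to\infty$, with $p$ and $\eps$ fixed.

Put $\xi\deq n_+^{-1}\log(1/\eps)$. Then $\xi\to0$ and $\xi d\geq H^2\log2$. For
each variable $x_v$, choose a set $B_v\subset\{1,\dots,d\}$ by including each
element independently with probability $\xi$. Substitute
$x_v=\prod_{i\in B_v}y_i$, and write $F^*$ for the function of
$y\in\{-1,1\}^d$ obtained from $F$.

\emph{Degrees.}
A monomial $x^S$ with $S\neq\emptyset$ becomes a monomial in $y$. Its degree is
binomial with parameters $d$ and
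\[
 \xi_S\deq\tfrac12\bigl(1-(1-2\xi)^{\abs S}\bigr)\in[\xi,\,\xi\abs S]\,.
\]
By Chernoff's bound, this degree lies in $[(1-\eps)d\xi_S,(1+\eps)d\xi_S]$ except
with probability $2e^{-\eps^2\xi d/3}$. There are only $e^{O(H\log H)}$ sets with
$1\leq\abs S\leq2H$. So, with probability $1-o(1)$, the estimate holds for all
of them.

On this event, distinct monomials of $g$ have distinct images, and therefore
$\norm{g^*}_2=1$. Moreover,
\[
 \spec g^*\subset[0,2d\xi\lambda_+]\,,\qquad
 \spec f_+^*\subset\bigl[(\tfrac12-\eps)d,\,d\bigr]\,.
\]
The second inclusion holds because $\xi_S\geq\frac12(1-\eps^2)$ when
$\abs S\geq n_+$.

\emph{Norms.}
Fix $y$ with at least $d/4$ negative coordinates. Over the choice of the sets
$B_v$, the $x_v$ are independent signs with mean in $[0,e^{-\xi d/2}]$. Their
joint density with respect to the uniform measure is at most
$(1+e^{-\xi d/2})^M\leq2$. The remaining points $y$ have total measure at most
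$e^{-d/8}$.

If $F$ is $g$ or $g-f_+$, then $\norm F_\infty\leq e^{O(H\log H)}$ by
\eqref{eq:coef}. Hence, averaging over the sets $B_v$,
\[
 \E\,\norm{F^*}_s^s\leq2\,\norm F_s^s+o(1)\,,\qquad1\leq s\leq3\,.
\]
By Markov's inequality, with probability at least $1/3$ we have both
\[
 \norm{g^*}_{2+\nu}^{2+\nu}\leq9A\,,\qquad
 \norm{g^*-f_+^*}_p\leq9\,e^{-\delta^{-3}/4}\,.
\]

Fix sets $B_v$ for which these bounds and the degree estimates all hold. By
\eqref{eq:flat} and \eqref{eq:small}, Lemma~\ref{lem:transfer}(ii) applies to
$g^*$ and $f_+^*$ with $b\deq(9A)^{-\delta^{-2}}$. It gives a non-zero $f$ with
the same spectrum as $f_+^*$ and
\[
 \norm{\cN f}_p\leq C_p\,d\xi\lambda_+\,\norm f_p
 \leq C_{p,\eps}\,d\,n_+^{-\delta/40}\,\norm f_p\,,
\]
where the last step uses \eqref{eq:gap}. Finally,
$n_+\geq k^m\geq H^{1/2}\geq c_\delta d^{1/6}$.
\end{proof}

\subsection{The corollaries}

\begin{proof}[Proof of the lower bounds in Corollary~\ref{cor:MN}]
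If $\spec f\subset[n,\infty)$ with $n\geq1$, then
$f=\int_0^\infty P_t\cN f\,\dd t$. Thus \eqref{eq:MN} implies
$R_p(n)\geq c''n^{1/a}$ for some $c''>0$. Comparing with \eqref{eq:HS} gives
$1/a\leq1-c\kappa_p$. Comparing with \eqref{eq:HS-one} gives
$1/a\leq C\log L/L$ for $p$ near $1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Jackson}]
The proof of \eqref{eq:HS} and Lemma~\ref{lem:transfer}(ii) provide a non-zero
Gaussian polynomial $f$ and a time $t\geq c_pn^{-(1-c\kappa_p)}$ such that
$\spec f\subset[n,\infty)$ and $\norm{P_tf}_p\geq\frac12\norm f_p$. Choose $v$
with $\norm v_q=1$ and $\E[v\,P_tf]=\norm{P_tf}_p$, and let $g\deq P_tv$.

If $\deg P<n$, then $\E[f(g-P)]=\norm{P_tf}_p$. Hence $\norm{g-P}_q\geq1/2$. On
the other hand, Gaussian integration by parts in Mehler's formula gives
$\abs{DP_tv}^2\leq(e^{2t}-1)^{-1}P_t(v^2)$. Since $q\geq2$, it follows that
$\norm{Dg}_q\leq(2t)^{-1/2}$.
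\end{proof}

\section{Tightness of the exponents}\label{sec:tight}

The matching halves of Theorems~\ref{thm:BM} and~\ref{thm:HS} come from the
following results of Eskenazis and Ivanisvili. To compare notation, note that
\[
 \kappa_p=\frac2\pi\arctan\frac{2-p}{2\sqrt{p-1}}
 =1-\frac2\pi\arcsin\frac{2\sqrt{p-1}}p\,.
\]

In Gaussian space, \cite{EIgauss} proves $M_p(n)\leq10n^{1+\kappa_p}$ for
$1\leq p\leq2$, and $G_p(n)\leq C_pn^{(1+\kappa_p)/2}$ for $1<p\leq2$. At $p=1$
the gradient bound is $G_1(n)\leq Cn$, obtained there by the rotation argument
of Maurey and Pisier. On the cube, \cite{EIcube} proves the same bound for
$M_p(n)$.

For $1<p\leq2$ and $\spec f\subset[n,\infty)$ on the cube, \cite{EIcube} also
proves
\[
 \norm{P_tf}_p\leq\Bigl(\frac{1-\tanh^a(t/2)}{1+\tanh^a(t/2)}\Bigr)^n\norm f_p\,,
 \qquad a\deq\frac1{1-\kappa_p}\,.
\]
This gives \eqref{eq:MN} for $t\leq1$, and the semigroup property extends it to
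all $t$. The upper bound in Corollary~\ref{cor:MN} follows. Integration in $t$
gives the lower bound in \eqref{eq:HS} on the cube. The central limit theorem
carries it to Gaussian space, as explained in \cite{EIgauss,EItail}.

Two quantitative questions remain. The first is the exact loss in the exponent.
As $p\uparrow2$, our arguments place it between $(\frac1{12}-o(1))\kappa_p$ and
$\kappa_p$, and we have not optimized the lower constant. The second is the rate
at which the exponent of $R_p$ vanishes as $p\downarrow1$. It lies between
$c\sqrt{p-1}$, by \eqref{eq:HS}, and the quantity $C\log L/L$ in
\eqref{eq:HS-one}.

\appendix

\section{Further comparisons with related work}\label{app:related}

\paragraph{Complex time.}
The bounds recalled in Section~\ref{sec:tight} average the operators $z^{\cN}$
over the lens on which they contract $L^p$. Complex exponentials are the
standard test functions for that lens; see Epperson \cite{Epperson}. They show
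that the lens cannot be enlarged, but this alone does not obstruct other
proofs, as the result of \cite{CCLZ} for $p\geq2$ demonstrates. For $p<2$, our
additional tool is the inequality \eqref{eq:type} for sums of independent
copies.

\paragraph{Logarithmic integrals.}
Lemma~\ref{lem:contour} is a classical outer function argument, of the kind
developed in Koosis's book \cite{Koosis}. A corner in the logarithm of a weight
has the same effect in the Markov inequality for $e^{-\abs x}$, whose factor is
$\log n$ by a theorem of Nevai and Totik \cite{NT}.

\paragraph{Composition and robust polynomials.}
Turning a gap for one function into a power gap by iterated composition is
standard in query complexity; see Nisan and Wigderson \cite{NW}. The idea of
making the error exponentially small in the degree, at a small proportional
cost in degree, comes from Sherstov's robust polynomials \cite{Sherstov}.
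Proposition~\ref{prop:amplify} is an $L^p$ version for unbounded inputs, and it
applies to lower as well as upper bounds on the spectrum.

\paragraph{Examples at $p=1$.}
Failures of the reverse inequality in $L^1$ appear in \cite{MN,IVX}. Boolean
functions of small influence that are close in $L^1$ to functions without low
degrees were studied by Dachman-Soled, Feldman, Tan, Wan, and Wimmer
\cite{DFTWW} under the name of approximate resilience. Those results concern
the $L^1$ norm and do not give a power loss at a fixed $p>1$.

\end{document}
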